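\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newenvironment{Proof}[1][Proof]{\noindent{\bf #1}: }{\hfill$\Box$\medskip}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\mathsf a}\newcommand{\tb}{\mathsf b}\newcommand{\tc}{\mathsf c}

\begin{document}
\title{Alternating sign matrices, square ice\\ and their local statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
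Let each entry $-1$ of an alternating sign matrix carry a weight $x\geq1$. We prove that,
near any point where the limit shape has a slope that is neither extremal nor flat, the
entries of a large random matrix converge in law to a Gibbs measure determined by that
slope alone, and that the variance of the height grows at least logarithmically. The
boundary conditions are arbitrary, so ordinary, U--turn and $\mu$--U--turn alternating
sign matrices are all included. For $x=2$ the flat slope is also covered, and we obtain
the conjecture of Cohn, Kenyon and Propp on the local statistics of domino tilings.
\end{abstract}

\section{Introduction}

Hamel and King~\cite{HK} gave a weighted enumeration of the alternating sign matrices
(ASMs) with a U--turn boundary whose column sums are prescribed by a strict partition
$\mu$, the $\mu$--UASMs. With ${\rm neg}(A)$ the number of entries $-1$ of $A$, their
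formula evaluates $\sum_A2^{{\rm neg}(A)}$ for every $\mu$. The weight $x^{{\rm neg}(A)}$
makes sense for any $x>0$, but only at $x=2$ is the associated square ice model one of
free fermions, equivalent to domino tilings~\cite{EKLP}. At $x=1$ the ASMs and UASMs have
been counted~\cite{Ze,Ku}, but these counts do not tell us how often a given pattern of
entries occurs at a given place. That is the question addressed here, for large matrices
and all $x\geq1$.

Much is known on larger scales. The rescaled height function converges to a limit shape
$\mathfrak h$, by the work of Sheffield~\cite{Sh} and Lammers and Tassy~\cite{LT}. For
uniform ASMs, Aggarwal~\cite{Ag1} established the arctic curve, Liao~\cite{Li} its
fluctuations, and Bufetov and Obukhov~\cite{BO} a formula for $\mathfrak h$. Formulae for
other weights have been announced by Bufetov~\cite{Bu}. On the scale of the lattice,
Cohn, Kenyon and Propp~\cite{CKP} conjectured that a random domino tiling of any large
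region looks locally like the translation invariant Gibbs measure of slope
$\nabla\mathfrak h$. Aggarwal~\cite{Ag2} proved the analogue for lozenge tilings, using
their determinantal structure. For square ice with $x\neq2$ that structure is missing,
and the fine results in the bulk that we know of, such as logarithmic
delocalisation~\cite{DKMO} and convergence to the Gaussian free field~\cite{DKLM,OA},
concern the flat state.

The simplest instance of our theorem concerns a uniformly random $n\times n$ ASM. Let
$(i,j)/n$ tend to a point at which $\mathfrak h$ has gradient
$p\in(-1,1)^2\setminus\{0\}$. Then
\begin{equation}
\PP(a_{i1}+a_{i2}+\cdots+a_{ij}=1)\longrightarrow\tfrac12(1+p_1).
\label{I.1}
\end{equation}
In general, for any $x\geq1$ and any boundary conditions, the height function $h$
satisfies
\begin{equation}
h(z+\cdot)-h(z)\ \Longrightarrow\ \nu_p,\qquad \Var h(z)\geq c\log n
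\label{I.2}
\end{equation}
at such sites $z=(i,j)$. Here $\nu_p$ is the Gibbs measure of slope $p$, which we show to
be unique. No averaging over $z$ is involved. We treat the flat slope $p=0$ only for
$x=2$. At that slope (\ref{I.2}) is false for $x>4$, where heights are
localised~\cite{GP}, and we leave it open for the other $x\in[1,4]$. We also leave open
the weights $x<1$.

The main new step is the variance bound. There is an irreversible system of moves of
vertical columns of heights that preserves the weights up to boundary terms, and that
drives any tilted surface up or down at non-zero speed. We use it in place of a
continuous symmetry in an argument of Mermin--Wagner type~\cite{MW}.

The paper is arranged as follows. Height functions are introduced in Section~2. In
Section~3 we check that the entropy of square ice is smooth, and in Section~4 this is
used to carry the slope from the macroscopic scale down to that of the lattice. The moves
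and the variance bound occupy Section~5. In Section~6 we deduce the translation
invariance and the uniqueness of local limits, and Section~7 contains the general theorem
and its specialisations.

\section{Alternating Sign Matrices}

We call points of $\ZZ^2$ sites and unit squares plaquettes, and write $Q_r=[-r,r]^2$. A
\emph{height function} is a function on the sites of a rectangle, or of the plane, that
changes by $\pm1$ along each edge and satisfies $h(z)\equiv z_1+z_2\pmod2$. It is extended
to plaquettes by bilinear interpolation. To a matrix $A$ we attach
\begin{equation}
h(i,j)=2\,(\mbox{sum of the entries in the $i\times j$ corner of $A$})-i-j.
\label{II.1}
\end{equation}
For an ASM we use the top left corner and for a $\mu$--UASM the bottom right one. The
conditions on partial sums, (UA2) and (UA3) of~\cite{HK}, say that $h$ is a height
function. The conditions on complete sums restrict only its boundary values.

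A plaquette has type $\ta$ if the heights at its SW and NE corners differ, type $\tb$ if
those at its other two corners differ, and type $\tc$ otherwise. The types are mutually
exclusive, and type $\tc$ corresponds to the entries $\pm1$.

\begin{Definition}
Fix $x\geq1$, and let $W(h)$ be the product of a factor $\sqrt x$ for each plaquette of
type $\tc$. If $f$ is the restriction of a height function to the boundary of a
rectangle, and possibly to further sites, then $Z(f)$ is the total weight of its
extensions to the rectangle, and $\PP_f=W/Z(f)$ is the resulting probability measure.
\end{Definition}

The sum of the entries in a rectangle is fixed by its boundary heights. Hence, under the
weight $x^{{\rm neg}}$, the conditional law of $h$ in any rectangle, given its values $f$
on the boundary and those outside, is $\PP_f$. A law for the increments of a height
function on $\ZZ^2$ with this property is a \emph{Gibbs measure}. It has \emph{slope} $p$
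if $h(z)-h(0)=p\cdot z+o(|z|)$ almost surely. The translation invariant Gibbs measures of
slope $p$ form the set ${\cal G}_p$. The set of \emph{liquid} slopes is
${\cal L}=(-1,1)^2\setminus\{0\}$ if $x\neq2$, and ${\cal L}=(-1,1)^2$ if $x=2$.

If $u$ is a real function with partial derivatives in $[-1,1]$, rounding down to the
correct parity gives a height function $\lfloor u\rfloor$. A partially defined $f$ of the
correct parity that is $1$--Lipschitz for the $\ell^1$ distance has a greatest extension
$f^+(z)=\min_y(f(y)+|z-y|_1)$ and a least extension $f^-$. To \emph{clamp} a height
function $g$ to $f$ is to replace it by $f^-\vee(g\wedge f^+)$. If $f$ and $g$ are within
$D$ of an affine function of slope $q\in(-1,1)^2$, then so is the clamped function, and
it equals $g$ at distances greater than $2D/(1-|q|_\infty)$ from the domain of $f$.

Up to a constant, $\log W$ is $-\frac18\log x$ times the sum of the squared height
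differences along diagonals. Since $x\geq1$, $W$ is log--supermodular. Thus $\PP_f$ is
stochastically increasing in $f$, and by the four functions theorem~\cite{AD}
\begin{equation}
Z(f)Z(f')\leq Z(f\vee f')Z(f\wedge f').
\label{II.2}
\end{equation}
We use this through a form of Sheffield's log--concavity~\cite{Sh}.

\begin{Lemma}\label{avg}
Given $f_0,\ldots,f_J$ with a common domain, there are $f'_0,\ldots,f'_J$, each within
$2$ of the mean of the $f_i$, such that $\prod Z(f_i)\leq\prod Z(f_i')$. Moreover
$\max_k\PP_f(h(z)=k)\leq C(\Var_fh(z))^{-1/2}$.
\end{Lemma}

\begin{Proof}
Replace a pair $f,f'$ by $(f-2)\vee f'$, $f\wedge(f'+2)$. This preserves their sum and,
by (\ref{II.2}), does not decrease the product. It decreases the sum of the squares of
all values if $f-f'\geq4$ somewhere, so repeating it proves the first claim. Applied to
two functions that differ only at $z$, by $4$, it shows that the law of $h(z)$ is
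log--concave. Such a law with largest atom $m$ decays geometrically on the scale $1/m$.
\end{Proof}

Finally we recall the variational principle~\cite{CKP,Sh,LT}, combined with Jensen's
inequality. For any positive weights of the three types there is a continuous concave
function $S$ on $[-1,1]^2$, the \emph{entropy}, such that on rectangles $R$ with sides of
order $N$
\begin{equation}
\log Z(f)\leq|R|\,S(q)+o(N^2)
\label{II.3}
\end{equation}
uniformly in $f$, where $q$ is the mean gradient of any extension of $f$. Equality holds
if $f$ is within $o(N)$ of an affine function with a fixed slope in $(-1,1)^2$. Unless
otherwise indicated, $S$ refers to the weights $1,1,\sqrt x$. It then has the symmetries
of the square.

\section{Square ice}

Only the following statement from this section is used later.

\begin{Theorem}\label{smooth}
On ${\cal L}$ the entropy $S$ is real analytic with negative definite Hessian.
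\end{Theorem}

For $x=2$ this is contained in~\cite{CKP}. In general it is a consequence of the Bethe
ansatz formula of Sutherland, Yang and Yang~\cite{SYY}, for which no novelty is claimed.
That formula was justified at $x=1$ in~\cite{BO}, where the endpoint identities and the
elliptic equation below also appear, following Kenyon and Prause~\cite{KP}. As we need
all $x\geq1$ and the Hessian, we give a proof. It is arranged so that the Bethe roots
stay near the real axis. In this section slopes are written as $p=(2s-1,2t-1)$.

Let $x=2+2\cos\gamma$, with $0\leq\gamma\leq2\pi/3$ if $x\leq4$ and $\gamma$ imaginary
otherwise. Put $[y]=\sin(\gamma y)/\sin(\gamma/2)$, which is analytic in $x$, and
\[
P(y)=\log\frac{[\frac12+y]}{[\frac12-y]},\qquad g=P',\qquad
K_r(\lambda)=\frac1{2\pi i}\frac d{d\lambda}\log\frac{[r+i\lambda]}{[r-i\lambda]},
\qquad K=K_1.
\]
If $x\leq4$, let $B_*=\infty$ and $\TT=\RR$. Otherwise let $B_*=\pi/(2|\gamma|)$ and
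$\TT=\RR/2B_*\ZZ$. For $0<r\leq1$ the function $K_r$ has constant sign, and its Fourier
transform on $\TT$ is $\sinh((w-r)k)/\sinh wk$ with $w=\pi/(2\gamma)$ if $x<4$, and
$e^{-r|k|}$ if $x\geq4$. In all cases
\begin{equation}
1+\widehat K=2\cosh(k/2)\,\widehat K_{1/2},\qquad
\re g(\beta+i\lambda)=\pi(K_{1/2+\beta}+K_{1/2-\beta})(\lambda).
\label{III.1}
\end{equation}

For $0<B<B_*$, convolution with $K$ on $I=[-B,B]$ has norm less than $1$ on $C(I)$. Put
$\chi=(1+K)^{-1}1$ and $\rho=(1+K)^{-1}K_{1/2}$. These functions are positive, and $\chi$
is uniformly bounded and tends locally uniformly to $1/(1+\widehat K(0))$ as $B\to B_*$;
compare~\cite{DKKMT}. For $x\leq2$ this is seen from the Neumann series, as $K\leq0$ and
$\|K\|_1\leq\frac13$. For $x>2$, let $\widehat R=\widehat K/(1+\widehat K)$. By
(\ref{III.1}), $R$ and $(1-R)K_{1/2}$ are positive functions on $\TT$, and
$\int R\leq\frac12$. The equation $(1+K)\phi=f$ on $I$ extends to
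$\phi=(1-R)f+R(1_{\TT\setminus I}\phi)$ on $\TT$, and iterating this gives the claims.

Write $\zeta=\beta+iB$. For holomorphic functions $f,f'$ that are real on the real axis,
put $f_\beta(\lambda)=f(\beta+i\lambda)$ and
\[
f^\sharp(\zeta)=\big((1+K)^{-1}f_\beta\big)(B),\qquad
\langle f,f'\rangle(\zeta)=\frac1{2\pi}\int_If_\beta\,(1+K)^{-1}f'_\beta,\qquad
\kappa(B)=1^\sharp.
\]
Since $K$ is a convolution, $\zeta$ and $\bar\zeta$ are the two endpoints of the segment
of integration and can be varied separately. Differentiating the integral equation gives
\begin{equation}
d\langle f,f'\rangle=\frac1\pi\im(f^\sharp f'^\sharp\,d\zeta),\qquad
\partial_{\bar\zeta}f^\sharp=\frac i{2\kappa}\frac{d\kappa}{dB}\,\overline{f^\sharp}.
\label{III.2}
\end{equation}
The coefficient in the second formula is a value of the resolvent kernel, independent of
$f$, and is identified by taking $f=1$. That formula shows that
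$\kappa^{-1}\re(f^\sharp d\zeta)$ is closed. For $|\beta|<\frac12$ define
$G=\langle1,g\rangle$ and $\tilde G=\kappa^{-1}\re P^\sharp$. Using
$\partial_\beta P^\sharp=g^\sharp$ and $\partial_\beta\langle1,P\rangle=G$, we find
\begin{equation}
P^\sharp=\kappa\tilde G+\frac{i\pi}\kappa G,\qquad
g^\sharp d\zeta=\kappa\,d\tilde G+\frac{i\pi}\kappa\,dG,\qquad
d\tilde G=\frac\pi{\kappa^2}(G_B\,d\beta-G_\beta\,dB).
\label{III.3}
\end{equation}
In particular $\dv(\kappa^{-2}\nabla G)=0$.

The function $G$ is even in $\beta$, and $\tilde G$ is odd. By (\ref{III.1}), $G$ is
bounded, tends to $0$ as $B\to0$, and tends uniformly to $\frac12$ as $B\to B_*$. As
$\beta\to\pm\frac12$ it tends to $\frac12(\chi+K\chi)(0)=\frac12$. By reflection, $G$ and
$\tilde G$ therefore extend analytically to all $\beta$, with $G(\zeta+1)=1-G(\zeta)$ and
$\tilde G(\zeta+1)=-\tilde G(\zeta)$. The maximum principle gives $0<G<1$. For
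$0<\beta_0<1$, the bounded solution $G(2\beta_0-\bar\zeta)-G(\zeta)$ on the strip
$\beta_0-1<\beta<\beta_0$ has non-negative boundary values, not all zero. Hopf's lemma
then gives
\begin{equation}
G_\beta>0\qquad\mbox{for }0<\beta<1.
\label{III.4}
\end{equation}
Let $s,\tilde s$ be the values of $G,\tilde G$ at $\zeta$, and $t,\tilde t$ their values
at $\zeta-\frac12$. Let $P_1(y)=P(y-\frac12)$ and $g_1=P_1'$.

\begin{Lemma}\label{bethe}
If $0<\beta<\frac12$, then $\max_{s'}\,(S(s',t)+\tilde ts')=\langle g_1,P\rangle$.
\end{Lemma}

\begin{Proof}
Give a column of plaquettes with parameter $\theta$ the weights $[1-\theta]$, $[\theta]$,
$[1]$, and let $S_\theta$ be the corresponding entropy, so that $S=S_{1/2}$. Fix
$\theta=\frac12-\beta$, and form a cylinder from $N$ columns with parameter $\theta$
followed by $N'\sim\eps N$ columns with parameter $\frac12$. Put $\omega=G(iB)$. Let $V$
be the row transfer matrix in the sector with $m=\lfloor\omega N\rfloor$ horizontal
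increments $+1$, with a factor $e^{NH}$ for a vertical increment $+1$ on one chosen
vertical line. It is irreducible, and its Perron eigenvalue $\Lambda$ satisfies
\begin{equation}
\lim\frac{\log\Lambda}N=F(\omega,\eps,H):=
\max_{s_0+\eps s_1=\omega,\ t'}\big(S_\theta(s_0,t')+\eps S(s_1,t')+Ht'\big).
\label{III.5}
\end{equation}
Indeed, for the lower bound use ${\rm tr}\,V^N\leq2^{N+N'}\Lambda^N$ and the equality case
of (\ref{II.3}) in the two blocks. For the upper bound, $\Lambda^{kN}$ is at most the sum
of the entries of $V^{kN}$. Apply (\ref{II.3}) to the two blocks, whose mean vertical
slopes agree with that on the chosen line up to $O(1/k)$, and let $N$ and then $k$ tend
to infinity.

Temporarily give the second block the parameter $\theta+v$, with $0\leq v\leq\beta$, and
write $\eps$ for $N'/N$. The algebraic Bethe ansatz~\cite[Ch.~VII]{KBI} associates a
vector with distinct numbers $\lambda_1,\ldots,\lambda_m$ satisfying
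\begin{equation}
\frac{P(i\lambda_j)+\eps P(v+i\lambda_j)+H}{2\pi i}
-\frac1N\sum_l\int_0^{\lambda_j-\lambda_l}K=y_j:=\frac{2j-m-1}{2N}.
\label{III.6}
\end{equation}
If this vector is non-zero, it is an eigenvector of $V$ with eigenvalue
\begin{equation}
[1-\theta]^N[1-\theta-v]^{N'}\prod_j\frac{[1-\beta-i\lambda_j]}{[\beta+i\lambda_j]}
+(-1)^me^{NH}[\theta]^N[\theta+v]^{N'}
\prod_j\frac{[1+\beta+i\lambda_j]}{[\beta+i\lambda_j]}.
\label{III.7}
\end{equation}

By (\ref{III.2}), $\omega=\int_I\rho$ increases from $0$ to $\frac12$, with derivative
$2\kappa\rho(B)>0$. We may thus vary $x$ at fixed $\omega$. Define $\lambda_j^0\in I$ by
$\int_0^{\lambda_j^0}\rho=y_j$. For $\eps=H=0$ these numbers solve (\ref{III.6}) up to
$O(1/N)$, and the Jacobian matrix there is
\[
\delta_{jl}\big(\rho(\lambda^0_j)+O(1/N)\big)+N^{-1}K(\lambda_j^0-\lambda_l^0).
\]
Dividing column $l$ by $\rho(\lambda_l^0)$ turns it into a Riemann sum for $1+K$, so its
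inverse is bounded on $\ell^\infty$ uniformly in $N$. Second derivatives are uniformly
bounded on a fixed complex $\ell^\infty$--ball. By the implicit function theorem, for
large $N$ and for $(\eps,H)$ in a polydisc independent of $N$, there is a solution with
$\|\lambda-\lambda^0\|_\infty=O(|\eps|+|H|+1/N)$. It is analytic in $\eps,H,v,x$, and the
bounds are uniform for $x$ in a compact interval. The $\lambda_j$ are distinct because
the $y_j$ are.

At $x=2$ and $v=H=0$ we have $K=0$. The component of the Bethe vector at positions
$n_1<\cdots<n_m$ is then a non-zero constant times the positive number
$\prod_{j<l}\sin\frac{\pi(n_l-n_j)}{N+N'}$. So (\ref{III.7}) equals the simple eigenvalue
$\Lambda$ near this point, and hence everywhere by analyticity. Now return to $v=\beta$.

For real $y,\lambda$ the quantity $|[y+i\lambda]|^2-[y]^2$ is non-negative and
independent of $y$. Also $[y]$ is log--concave on $(0,\frac32)$. Hence
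$|[1+\beta+i\lambda]/[1-\beta-i\lambda]|\leq[1-\theta]/[\theta]$. As $m<N/2$, the second
term of (\ref{III.7}) is negligible for small $\eps$ and $H$. Therefore
\[
F=\log[1-\theta]-\lim\re\frac1N\sum_jP_1(\beta+i\lambda_j).
\]
These normalised sums are bounded holomorphic functions on the polydisc. Differentiating
(\ref{III.6}) at $\eps=H=0$ shows that $-2\pi i\rho\,\partial_H\lambda_j$ and
$-2\pi i\rho\,\partial_\eps\lambda_j$ are, up to $O(1/N)$, the values at $\lambda_j^0$ of
$\chi$ and of $(1+K)^{-1}P_\beta$. With Cauchy's estimates this gives
\[
F(\omega,\eps,H)=F(\omega,0,0)+Ht+\eps\langle g_1,P\rangle+O(\eps^2+H^2).
\]
Moreover $F(\omega,0,0)=\log[1-\theta]-\int_IP_1(\beta+i\lambda)\rho(\lambda)\,d\lambda$,
whose derivative in $\omega$ is $-\kappa^{-1}\re P_1^\sharp=-\tilde t$ by (\ref{III.2}).

Now compare with (\ref{III.5}). Differentiability in $H$ shows that $t$ is the only
maximiser of $S_\theta(\omega,\cdot)$. So the maximising $t'$ is close to $t$ for all
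arguments of $F$ close to $(\omega,0,0)$, and
\[
F(\omega,\eps,0)=\max_{s_1}\big(F(\omega-\eps s_1,0,0)+\eps S(s_1,t)\big)+o(\eps).
\]
The terms of order $\eps$ give the lemma.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{smooth}]
By (\ref{III.2}) and (\ref{III.3}),
$d\langle g_1,P\rangle=\tilde s\,dt+s\,d\tilde t$, and $(t,\tilde t)$ are local
coordinates for $0<\beta<\frac12$ by (\ref{III.4}). Thus the maximum in Lemma~\ref{bethe}
is attained at $s'=s$. Since that maximum is concave in $t$, the vector
$(-\tilde t,\tilde s)$ is a supergradient of $S$ at $(s,t)$. This extends to all $\zeta$
by continuity and symmetry, because $\zeta\mapsto\zeta+\frac12$ rotates both this vector
and the slope through a right angle. By concavity the quadratic form
\begin{equation}
d\tilde s\,dt-d\tilde t\,ds=\pi\kappa^{-2}J\,|d\zeta|^2,\qquad J=s_Bt_\beta-s_\beta t_B,
\label{III.8}
\end{equation}
is non-positive.

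Suppose that $J=0$ at some point. By (\ref{III.4}), one of $s,t$ has non-zero gradient
there. Subtracting a multiple of it from the other gives a non-constant solution of
$\dv(\kappa^{-2}\nabla u)=0$ with a critical point. Its leading non-constant Taylor term
is a harmonic polynomial of degree at least $2$, all of whose directional derivatives
change sign. Then $J$ changes sign, which is impossible. Hence $\zeta\mapsto(s,t)$ is a
local diffeomorphism from the cylinder $(\RR/2\ZZ)\times(0,B_*)$ to the open unit square
without its centre. It is proper, because $(s,t)$ tends to the boundary as $B\to0$ and to
the centre as $B\to B_*$. So it is onto. Thus $S$ has an analytic gradient there, and its
Hessian is the negative definite form (\ref{III.8}).
\end{Proof}

\section{Flatness}

We now show that a slope imposed on the boundary of a square persists on every smaller
scale. The scheme is that of large scale regularity in homogenisation~\cite{AS}; an
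induction on scales is also central to~\cite{Ag2}. Constants are uniform for slopes $q$
in a compact set ${\cal K}\subset{\cal L}$.

\begin{Lemma}\label{rate}
If $f$ is within $D$ of an affine function of slope $q$ on the boundary of a square of
side $L$, then $|\log Z(f)-L^2S(q)|\leq C(LD+L^{5/3})$.
\end{Lemma}

\begin{Proof}
We may assume that $L$ is large and $D/L$ small. Let $a_L=\log Z(\lfloor q\cdot z\rfloor)$
for the square $[0,L]^2$. Across an inner or outer frame of width $w\geq C(D+1)$ we can
join $f$ to a translate of such boundary values. All weights are at least $1$, so
$a_{L-2w}\leq\log Z(f)\leq a_{L+2w}$. Packing squares into a much larger one gives
$a_L\leq(L+C)^2S(q)$ in the same way.

For the lower bound on $a_L$, let $M$ be a large even multiple of $L$. Consider the
height functions with $h(0)=0$ and $h(z+Me_i)=h(z)+m_i$, where $m_i=Mq_i+O(1)$ is even,
weighted by $W$ on one period. Their partition function $Z_M$ is at least
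$\exp(M^2S(q)-o(M^2))$, and $\EE h(z)=m\cdot z/M$ by translation invariance. As
in~\cite{CEP}, reveal the heights along a path from $0$ to $z$. By monotonicity each step
changes the conditional mean of $h(z)$ by at most $2$. Azuma's inequality then shows
that, with probability at least $1-CLe^{-cL^{1/3}}$, the boundary values $f$ on a given
square of side $L$ have $D\leq L^{2/3}$. Decomposing the Shannon entropy along the grid
of mesh $L$ gives $\log Z_M\leq CM^2/L+(M/L)^2\,\EE\log Z(f)$. Letting $M\to\infty$, we
get $L^2S(q)\leq a_{L+2w}+CL$ for $w\geq CL^{2/3}$.
\end{Proof}

\begin{Lemma}\label{tangent}
Let $h$ be any height function on a square $Q$ of side $\ell$, with mean gradient
$q+d$. Then
\[
\ell^{-2}\log Z(h|_{\partial Q})\leq S(q)+\nabla S(q)\cdot d-c|d|^2+C\ell^{-1/12}.
\]
\end{Lemma}

\begin{Proof}
Extend $h$ to the plane and let $v$ be a mollification of $h-q\cdot z$ on the scale
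$\ell^{3/4}$. Put $J=\lceil\ell^{1/12}\rceil$ and $u=q\cdot z-v/J$. The mean of $h$ and
$J$ copies of $\lfloor u\rfloor$ is within $C\ell^{3/4}$ of $q\cdot z$. Lemmas~\ref{avg}
and~\ref{rate}, applied on $\partial Q$, give
\[
\log Z(h)+J\log Z(\lfloor u\rfloor)\leq(J+1)(\ell^2S(q)+C\ell^{7/4}).
\]
On squares of side $\lfloor\ell^{1/2}\rfloor$, $u$ is within $C\ell^{1/4}$ of an affine
function. Fixing the heights to be $\lfloor u\rfloor$ on a grid of that mesh, we obtain
from Lemma~\ref{rate} and Taylor's theorem
\[
\log Z(\lfloor u\rfloor)\geq\int_QS(\nabla u)-C\ell^{11/6}
\geq\ell^2\big(S(q)-J^{-1}\nabla S(q)\cdot d\big)-C\ell^{11/6}.
\]
This proves the bound without the term $-c|d|^2$. To recover that term, apply the bound
at $q+\alpha d$ instead of $q$, for a small fixed $\alpha>0$, and use
Theorem~\ref{smooth}.
\end{Proof}

Let $\ell=\lfloor\sqrt L\rfloor$. For each of the $\ell^2$ positions of a grid of mesh
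$\ell$, let $\Phi(h)=\sum_Q\log Z(h|_{\partial Q})$, summed over the cells
$Q\subset Q_L$. Call $h$ \emph{good} on $Q_L$ if $\Phi(h)\geq\Phi(h')-C_0L^{3/2}$ for
every position of the grid and every $h'$ that agrees with $h$ on $\partial Q_L$. Only
$O(L^{3/2})$ sites are not interior to a cell. Summing over their heights shows that, for
$C_0$ large and any boundary values,
\begin{equation}
\PP_f(h\mbox{ is good on }Q_L)\geq1-e^{-L}.
\label{IV.1}
\end{equation}
The next two lemmas are deterministic. We write $h_L(y)=h(Ly)/L$, and a bar denotes the
moving average over squares of side $\ell/L$.

\begin{Lemma}\label{comp}
Let $h$ be good on $Q_L$, and let $R$ be $Q_1$ or a disc in it. Let $u\in C^2(Q_1)$
satisfy $\nabla u\in{\cal K}$ and $|D^2u|\leq1$, and suppose that $h_L\leq u$ on
$\partial R$. Then $w=1_R\max(h_L-u,0)$ satisfies
\begin{equation}
c\int|\nabla\bar w|^2+\int w\,\dv\big(\nabla S(\nabla u)\big)\leq CL^{-1/24}.
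\label{IV.2}
\end{equation}
In particular, if $\dv(\nabla S(\nabla u))\geq\eta>0$, then
$\max w^3\leq CL^{-1/24}/\eta$.
\end{Lemma}

\begin{Proof}
Let $U=\lfloor Lu(\cdot/L)\rfloor$, and let $h'$ equal $h\wedge U$ in $LR$ and $h$
elsewhere. The cells meeting the boundary of $LR$ contribute $O(L^{3/2})$ to
$\Phi(h)-\Phi(h')$. By (\ref{II.2}) and the last two lemmas, a cell inside $LR$
contributes at most
\[
\log Z(h\vee U)-\log Z(U)\leq\ell^2\big(\nabla S(q)\cdot d-c|d|^2+C\ell^{-1/12}\big),
\]
where $q$ is the value of $\nabla u$ at its centre and $d$ is the mean of $\nabla w$ on
it. The total is at least $-C_0L^{3/2}$. Average over the positions of the grid and
integrate by parts. The last claim follows because $w$ is Lipschitz.
\end{Proof}

\begin{Lemma}\label{improve}
There are an integer $M\geq2$ and constants $\eps_*,C>0$ with the following property. Let
$h$ be good on $Q_L$ and within $\eps L$ of an affine function of slope $q\in{\cal K}$
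there, where $L^{-1/100}\leq\eps\leq\eps_*$. Then on $Q_{L/M}$ it is within
$\frac12\eps L/M$ of an affine function of slope $q'$, with $|q'-q|\leq C\eps$.
\end{Lemma}

\begin{Proof}
Take any sequence of such data with $\eps\to0$ and $q\to q_\infty$. Write
$h_L=a+\eps v$, with $a$ affine of slope $q$ and $|v|\leq1$. Note that
$L^{-1/24}=o(\eps^4)$ and that $v-\bar v\to0$ uniformly. It suffices to show that a
subsequence of the $v$ converges uniformly on $|y|\leq\frac15$ to a solution $V$ of
$\sum S_{ij}(q_\infty)\partial_i\partial_jV=0$. Indeed, such a $V$ has bounded first and
second derivatives near $0$, so on $Q_{1/M}$ it is within $1/(4M)$ of its tangent plane
once $M$ is large.

Apply (\ref{IV.2}) on the unit disc with $u=a+\eps(8|y|^2-4)$. As $u<h_L$ for
$|y|\leq0.6$, the integral of $|\nabla\bar v|^2$ over $|y|\leq\frac12$ is bounded. So
$\bar v$ is bounded in $H^1$ on some circle of radius $r\in[\frac14,\frac12]$. Along a
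subsequence, $r$ converges and the values of $v$ on the circle converge uniformly to a
continuous function. Let $V$ solve the Dirichlet problem with this boundary function, and
let $V_\delta$ be a polynomial solution within $\delta$ of $V$ on the limiting disc. Far
enough along the sequence,
\[
u=a+\eps(V_\delta+3\delta-\delta|y|^2)
\]
exceeds $h_L$ on the circle and satisfies $\dv(\nabla S(\nabla u))\geq c\,\eps\delta$. By
Lemma~\ref{comp}, $h_L\leq u+o(\eps)$ inside. The same argument for $-h$ gives a lower
bound, and $\delta$ is arbitrary.
\end{Proof}

\begin{Theorem}\label{flat}
Let $p\in{\cal L}$, and let $f$ be within $\delta n$ of an affine function of slope $p$
on $\partial Q_n$, where $\delta\leq\delta_0(p)$. Then for $z\in Q_{n/2}$ and
$1\leq r\leq n/2$,
\[
\PP_f\Big(\max_{y\in Q_r}|h(z+y)-h(z)-p\cdot y|>C(\delta+r^{-1/100})r\Big)\leq Ce^{-r}.
\]
\end{Theorem}

\begin{Proof}
We may assume that $r$ is large. By (\ref{IV.1}) we may also assume that $h$ is good on
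$Q_n$, and on $z+Q_L$ for each power $L$ of $M$ in $[r,n/2]$. Put
$\eps=\delta+n^{-1/100}$, and let $a$ be the rescaled affine function. Lemma~\ref{comp},
with $u=a+\eps(3-|y|^2)$, and its mirror image give $|h_n-a|\leq C\eps$. Now apply
Lemma~\ref{improve} on the successive scales $L_j=M^{-j}L_0$, starting from the largest,
with $\eps_j=C2^{-j}\eps+L_j^{-1/100}$. The slope changes in total by
$O(\sum\eps_j)=O(\delta+r^{-1/100})$, so it stays in a compact neighbourhood of $p$.
\end{Proof}

Since $|p|_\infty<1$, it follows, after decreasing $\delta_0$, that for any horizontal or
vertical segment $T$ of at most $n/2$ sites with an end in $Q_{n/2}$,
\begin{equation}
\PP_f(h\mbox{ is monotone on }T)\leq Ce^{-|T|}.
\label{IV.3}
\end{equation}

A \emph{$p$--sequence} is a sequence of boundary values $f_n$ on $\partial Q_n$, for
integers $n\to\infty$, that are within $o(n)$ of affine functions of slope $p$. Its
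\emph{limit states} are the subsequential limits in law of the increments of $h$ under
$\PP_{f_n}$. These are Gibbs measures, and they obey Theorem~\ref{flat} with $\delta=0$
for all $z$ and $r$. In particular they have slope $p$, and so does any limit of averages
of their translates.

\section{Towers}

\begin{Definition}
A vertical segment $T$ of sites is a \emph{tower of sign} $\sigma=\pm1$ in $h$ if every
$z\in T$ has its left, right and upper neighbours at height $h(z)+\sigma$, and the lowest
site of $T$ has its lower neighbour at that height too. An \emph{inverted tower} is
defined by exchanging up and down.
\end{Definition}

Adding $2\sigma$ to the heights on a tower gives a height function $h^T$, in which $T$ is
an inverted tower of sign $-\sigma$. For each $T$ this is a bijection. Moves of this kind
were introduced for tilings by Luby, Randall and Sinclair~\cite{LRS}. Irreversible
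dynamics preserving Gibbs measures are known for dimers~\cite{To} and for the six vertex
model~\cite{BB,NP}, and (\ref{V.2}) below is a form of the commutation relation between
the transfer matrix and the XXZ Hamiltonian~\cite{Su}.

If the left, right and upper neighbours of $z$ have equal heights, put
$\alpha(z)=x^{1-k}$, where $k$ is the number of the two sites $z+e_2\pm e_1$ that have
height $h(z)$. Otherwise put $\alpha(z)=0$. When $\alpha(z)\neq0$, the site $z$ is the
top of exactly one tower, found by following the column downwards for as long as $h$ is
monotone, provided that this run ends. Define $\alpha^*$ by exchanging up and down.

\begin{Lemma}
If $T$ is a tower with top $z$ and bottom $z'$, then
\begin{equation}
W(h)\,\alpha(z;h)=W(h^T)\,\alpha^*(z';h^T).
\label{V.1}
\end{equation}
Let $\varphi(z)$ be the indicator of $h(z-e_1)=h(z+e_1)$, and let $\tau=-1,1,0$ on
plaquettes of type $\ta,\tb,\tc$. If $\tau_L,\tau_R$ are its values to the left and right
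of the edge from $z$ to $z+e_2$, then
\begin{equation}
\alpha(z)-\alpha^*(z+e_2)=\frac x2(\tau_L-\tau_R)
+\frac{x-2}2\big(\varphi(z+e_2)-\varphi(z)\big).
\label{V.2}
\end{equation}
\end{Lemma}

\begin{Proof}
A plaquette with two corners in $T$ is not of type $\tc$, either before or after the
move. If $k$ of the two plaquettes above $z$ and $k'$ of the two below $z'$ have type
$\tc$ before the move, then $2-k$ and $2-k'$ do afterwards. So
$W(h^T)/W(h)=x^{2-k-k'}$, while $\alpha=x^{1-k}$ and $\alpha^*=x^{k'-1}$. Identity
(\ref{V.2}) is read off from the nine pairs of left and right types:
\[
\begin{array}{c|ccccccccc}
&\ta\ta&\tb\tb&\tc\tc&\tb\ta&\ta\tb&\tb\tc&\tc\ta&\ta\tc&\tc\tb\\ \hline
\alpha(z)&0&0&1/x&x&0&1&1&0&0\\
\alpha^*(z+e_2)&0&0&1/x&0&x&0&0&1&1\\
\varphi(z)&0&0&1&1&1&1&1&0&0\\
\varphi(z+e_2)&0&0&1&1&1&0&0&1&1
\end{array}
\]
\end{Proof}

The point of (\ref{V.2}) is that the sum of $\alpha-\alpha^*$ over a rectangle depends
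only on the heights near its boundary. When $x=2$ we keep only the towers of sign $+1$
and their images, and set $\alpha,\alpha^*$ to zero for the others. This multiplies
(\ref{V.2}) by the indicator of $h(z+e_2)>h(z)$. The sum still telescopes, because the
two vertical increments of a plaquette of type $\ta$ or $\tb$ are equal.

The \emph{speed} at a site $z$ is
\begin{equation}
j(z)=\EE\sum_{{\rm towers}\ T\ni z}\sigma(T)\,\alpha({\rm top}\,T).
\label{V.3}
\end{equation}
Under $\PP_{f_n}$ we restrict the sum to $|T|\leq\sqrt n$ and write $j_n(z)$.

\begin{Theorem}\label{MW}
For a $p$--sequence with $p\in{\cal L}$, a fixed site $z$ and all large $n$,
\[
\Var_{f_n}h(z)\geq c(p)\,j_n(z)^2\log n.
\]
\end{Theorem}

\begin{Proof}
Let $T$ run over the vertical segments with $|T|\leq\sqrt n$ and top in $Q_{n/2}$, and put
\[
U_T=\alpha^*({\rm bottom}\,T)\,1[T\mbox{ is an inverted tower}]
-\alpha({\rm top}\,T)\,1[T\mbox{ is a tower}].
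\]
This is a bounded function of the heights within $\ell^\infty$--distance $1$ of $T$. By
(\ref{V.1}), its conditional mean given the heights outside $T$ is zero. Hence
$c_{TT'}=\EE\,U_TU_{T'}$ vanishes unless $T$ and $T'$ are within distance $1$. By
(\ref{IV.3}), $|c_{TT'}|\leq Ce^{-(|T|+|T'|)/2}$.

By (\ref{IV.3}) again, outside an event of probability $O(e^{-\sqrt n/2})$ each site $y$
of $Q_{2n/5}$ contributes exactly $\alpha^*(y)-\alpha(y)$ to $\sum U_{T'}$, as the bottom
of an inverted tower and as the top of a tower. By (\ref{V.2}), $\sum U_{T'}$ then agrees
with a function, of size $O(n^2)$, of the heights outside $Q_{n/3}$. Consequently
\begin{equation}
\sum_{T'}c_{TT'}=O(e^{-\sqrt n/3})\qquad\mbox{if the top of $T$ lies in }Q_{n/4}.
\label{V.4}
\end{equation}

Choose $\xi:\ZZ^2\to[0,1]$ equal to $1$ on $Q_{2\sqrt n}$ and to $0$ outside $Q_{n/4}$,
and linear in $\log|y|_\infty$ in between. Then $\sum|\nabla\xi|^2\leq C/\log n$. Put
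$\xi_T=\xi({\rm top}\,T)$ and $X=\sum\xi_TU_T$. We have $\EE X=0$ and
\[
\EE X^2=\sum_T\xi_T^2\sum_{T'}c_{TT'}-\frac12\sum_{T,T'}(\xi_T-\xi_{T'})^2c_{TT'}
\leq\frac C{\log n},
\]
by (\ref{V.4}) and the decay of $c_{TT'}$. On the other hand $\EE\,U_Th(z)=0$ unless
$z\in T$. In that case $\xi_T=1$ and $h^T(z)-h(z)=2\sigma$, so (\ref{V.1}) gives
$\EE\,Xh(z)=2j_n(z)$. Now apply the Cauchy--Schwarz inequality.
\end{Proof}

It remains to see that the speed does not vanish. We compare the heights above a row with
their mirror images below it.

\begin{Lemma}\label{speed}
Let $\nu\in{\cal G}_p$ with $p\in{\cal L}$. If $p_2>0$, or if $x=2$, then the speed of
$\nu$ is positive.
\end{Lemma}

\begin{Proof}
The sum (\ref{V.3}) converges absolutely, by (\ref{IV.3}) and the Gibbs property. For
$x=2$ all its terms are non-negative, and clamping shows that the origin is a local
minimum with positive probability. So let $x\neq2$ and $p_2>0$, and normalise $h(0)=0$.

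Let $Y_k$ equal $\alpha(ke_2)$ if each of $0,e_2,\ldots,ke_2$ is lower than its left,
right and upper neighbours, and zero otherwise. Given the heights on the horizontal axis,
$Y_k$ is an increasing function of those above it, because $x\geq1$. The towers of sign
$+1$ contribute $\sum_k\EE Y_k(h)$ to $j(0)$. By (\ref{V.1}), those of sign $-1$
contribute $-\sum_k\EE Y_k(h^*)$, where $h^*(z_1,z_2)=h(z_1,-z_2)$. It is therefore
enough to prove that $\EE Y_k(h)\geq\EE Y_k(h^*)$, with strict inequality for $k=0$.

Let $E$ be the event that $h(\pm e_1)=1$ and that $h>h^*$ at $ke_2$ for all $k\geq1$.
Some height function $g\in E$ is at bounded distance from $p\cdot z$. To construct it,
prescribe $g(\pm e_1)=1$ and $g(\pm ke_2)=\pm\lfloor\min(k,2+p_2(k-2))\rfloor$ for
$k\geq0$, and clamp $\lfloor p\cdot z\rfloor$ to these values. For almost every $h$ and
large $L$, replace $h$ in $Q_L$ by $g$ clamped to $h|_{\partial Q_L}$. The result equals
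$g$ on $Q_{L/2}$ and is within $o(L)$ of $p\cdot z$ on $Q_L$, so it lies in $E$. Thus $E$
has positive probability given any tail event. Horizontally invariant events are tail
events up to null sets. By the ergodic theorem, horizontal translates of $E$ almost
surely occur infinitely often in both directions.

Now condition on the unordered pairs $\{h(z),h^*(z)\}$ for $z_2\geq0$. Since
$W$ is log--supermodular with pair interactions, the signs of $h-h^*$ at the sites where
it is non-zero form a ferromagnetic Ising model in zero field, in which adjacent signs
must agree. The sign is $+$ far up each column, as $p_2>0$. So $E$ and its translates are
determined by the conditioning. Two such translates and a high horizontal segment enclose
an arbitrarily large rectangle standing on the axis, all of whose boundary signs are $+$.
Inside it, the law of the signs dominates that of their negatives. This gives the required
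inequality for the conditional means. On $E$ we have $Y_0(h)>0=Y_0(h^*)$.
\end{Proof}

\begin{Corollary}\label{deloc}
For any $p$--sequence with $p\in{\cal L}$, we have $\liminf\Var_{f_n}h(0)/\log n>0$ and
$\max_k\PP_{f_n}(h(0)=k)\to0$.
\end{Corollary}

\begin{Proof}
After a rotation, Lemma~\ref{speed} applies. Pass to any subsequence having a limit state
$\nu$. Some limit of averages of translates of $\nu$ lies in ${\cal G}_p$. By
(\ref{IV.3}) its speed is the limit of the averaged speeds, so $j(z)>0$ under $\nu$ for
some $z$. Also $j_n(z)\to j(z)$. Apply Theorem~\ref{MW}, the bound
$|h(z)-h(0)|\leq|z|_1$, and Lemma~\ref{avg}.
\end{Proof}

\section{Gibbs measures}

\begin{Theorem}\label{TI}
Every limit state of a $p$--sequence with $p\in{\cal L}$ belongs to ${\cal G}_p$.
\end{Theorem}

\begin{Proof}
Only translation invariance remains to be shown. Let $F$ be an increasing function, with
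values in $[0,1]$, of finitely many differences $h(z)-h(0)$. The means of such functions
determine the law. Consider boundary values $f\leq f'\leq f+2$ on a square. Put
$\phi(k)=\EE_f(F\mid h(0)=k)$, extended by $1$ below the range of $h(0)$ and by $0$ above
it, and define $\phi'$ from $f'$. Monotonicity and invariance under adding $2$ show that
$\phi$ is non-increasing and that $\phi(k)\leq\phi'(k)\leq\phi(k-2)$. The law of $h(0)$
under $\PP_{f'}$ lies stochastically between those of $h(0)$ and $h(0)+2$ under $\PP_f$.
Hence
\[
\EE_f\,\phi(h(0)+2)\leq\EE_{f'}F\leq\EE_f\,\phi(h(0)-2).
\]
As $\phi$ has total variation $1$, we get
$|\EE_{f'}F-\EE_fF|\leq\max_k\PP_f(h(0)=k)$.

Now sample $h$ from $\PP_{f_n}$ and put $h'=h(\cdot+e_i)+1$, so that
$h\leq h'\leq h+2$. Let $f,f'$ be their restrictions to
$\partial Q_{\lfloor n/2\rfloor}$. Then $\EE F(h')-\EE F(h)=\EE(\EE_{f'}F-\EE_fF)$. This
tends to zero by Theorem~\ref{flat} and Corollary~\ref{deloc}.
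\end{Proof}

For $x=1$ and $x=2$ the next theorem is due to Sheffield~\cite{Sh}. We adapt his cluster
swapping, using bonds like those in~\cite{GP}. We need two general results. The first is
the theorem of Lanford and Ruelle~\cite[Ch.~4]{Ru}: on a subshift of finite type with
local weights, an invariant measure that maximises the \emph{pressure}, meaning specific
entropy plus mean log--weight, is a Gibbs measure. The second is that of Burton and
Keane~\cite{BK}: in a translation invariant percolation on $\ZZ^2$, diagonal bonds being
allowed, almost surely no cluster has three or more ends.

\begin{Theorem}\label{unique}
For $p\in{\cal L}$ the set ${\cal G}_p$ has exactly one element, denoted by $\nu_p$.
\end{Theorem}

\begin{Proof}
It is non-empty by Theorem~\ref{TI}. Let $h,h'$ be independent samples of
$\nu,\nu'\in{\cal G}_p$. The integer function $D=(h-h')/2$ is defined up to a constant,
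whose parity we choose by a fair coin. Call a site odd or even according to the parity
of $D$.

Join adjacent odd sites by bonds. Next consider a plaquette whose corners are alternately
odd and even. The product of its two weights is $x$ if $D$ is constant on both diagonals,
and $1$ otherwise. Join its odd corners with probability $1-1/x$ in the first case, with
probability $1$ if $D$ differs at the even corners, and never if $D$ differs at the odd
ones. The triple formed by the increments, parities and bonds then has local weights, in
which such a plaquette has weight $1$ whenever its bond is absent. The function $D$ is
constant on each cluster of odd sites.

To \emph{flip} a cluster, exchange the increments of $h$ and $h'$ on all edges with an
end in it. In each plaquette this does nothing, or exchanges $h$ and $h'$, or reflects
$D$ at one corner of an alternating plaquette with no bond. So it produces another
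admissible triple with the same local weights and the same clusters. If $D$ is held fixed
on the flipped cluster, it changes by $\pm2$ on each component of the complement.

Suppose that all clusters are almost surely finite. Flipping those that meet a given box
is then a measure preserving involution, and it exchanges the increments of $h$ and $h'$
in that box. Hence $\nu=\nu'$.

Suppose instead that infinite clusters occur with positive probability. Conditioning on
$h'$, and on $h$ outside a square around $z$ that avoids the origin,
Corollary~\ref{deloc} gives $\PP(D(z)=D(0))\to0$ as $|z|\to\infty$. So infinite clusters,
whose union has positive density when they exist, are then infinite in number. Flip each
of them independently with probability $\frac12$, and call the resulting translation
invariant law $\pi$.

Add the field $-\nabla S(p)\cdot(\nabla h+\nabla h')$ to the log--weights, which does not
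change the Gibbs property. By (\ref{II.3}) and subadditivity of entropy, the pressure of
any invariant law of triples is at most $2S(p)-2p\cdot\nabla S(p)$. By
Theorem~\ref{smooth} and the ergodic theorem, equality forces both height functions to
have slope $p$. The original triple attains this bound, by the equality case of
(\ref{II.3}). Inside a box of side $L$ it can be recovered from the flipped triple and
$O(L)$ coins, so $\pi$ attains the bound too. Thus $\pi$ is a Gibbs measure, and under
$\pi$ both functions have slope $p$.

Consider a box that meets exactly $M$ infinite clusters, with $M$ large. Flipping all
clusters negates the increments of $D$, and flipping a finite cluster does not affect the
differences of $D$ between infinite ones. So after the random flips each such difference
has conditional mean zero and variance at most $4M$. By Chebyshev's inequality and the
pigeonhole principle, with positive $\pi$--probability there are three infinite clusters
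on which $D$ has the same value $k$.

In that event take $L$ large, and replace $h$ in $Q_L$ by $h'+2k$ clamped to
$h|_{\partial Q_L}$. Both slopes are $p$, so the new $D$ equals $k$ on $Q_{L/2}$.
Everywhere it lies between the old $D$ and $k$. Hence the sites of the three clusters
remain odd, and each of their bonds either remains admissible or is bypassed by two bonds
between adjacent odd sites. They can thus be merged into one cluster with at least three
ends. By the Gibbs property such a cluster exists with positive $\pi$--probability, in
contradiction with the theorem of Burton and Keane.
\end{Proof}

\section{Local Statistics}

Theorems~\ref{TI} and~\ref{unique} show that a $p$--sequence has only one limit state.
Together with Corollary~\ref{deloc}, this is our main result.

\begin{Theorem}\label{main}
Let $x\geq1$ and $p\in{\cal L}$. Let $f_n$ be any boundary values on $\partial Q_n$ that
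are within $o(n)$ of affine functions of slope $p$. Then under $\PP_{f_n}$ the increments
of $h$ converge in law to $\nu_p$, and $\liminf\Var h(0)/\log n>0$.
\end{Theorem}

Conditioning on the boundaries of large squares gives a classification in which
translation invariance is not assumed.

\begin{Corollary}
For $p\in{\cal L}$, the only Gibbs measure of slope $p$ is $\nu_p$. Under it,
$\Var(h(z)-h(0))\geq c(p)\log|z|$ for large $|z|$.
\end{Corollary}

For general regions we obtain (\ref{I.2}).

\begin{Corollary}\label{domain}
Let $h_n$ be the height function of square ice with weight $x\geq1$ in any sequence of
regions, with any boundary conditions. Suppose that $n^{-1}h_n(n\,\cdot)$ converges in
probability to a deterministic function $\mathfrak h$, uniformly near an interior point
$y$. Suppose also that $\mathfrak h$ is differentiable at $y$, with gradient
$p\in{\cal L}$. Then for any sites $z_n$ with $z_n/n\to y$,
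\[
h_n(z_n+\cdot)-h_n(z_n)\ \Longrightarrow\ \nu_p,\qquad
\liminf\frac{\Var h_n(z_n)}{\log n}>0.
\]
\end{Corollary}

\begin{Proof}
Choose integers $r_n\geq\sqrt n$ with $r_n/n\to0$ so slowly that $|z_n-ny|$, and the
difference between $h_n$ and $n\mathfrak h(\cdot/n)$, are $o(r_n)$ in probability. On the
boundary of $z_n+Q_{r_n}$ the heights are then within $o(r_n)$ of an affine function of
slope $p$, with probability tending to $1$. Condition on them and apply
Theorem~\ref{main}, using the law of total variance for the second claim.
\end{Proof}

By (\ref{II.1}), matrix entries and their partial sums are functions of the increments of
$h$. This gives the following, of which (\ref{I.1}) is a special case.

\begin{Corollary}
Choose an ASM, a UASM or a $\mu$--UASM with probability proportional to
$x^{{\rm neg}(A)}$, where $x\geq1$, and let its size tend to infinity. Suppose that the
height function has a limit shape, with gradient $p\in{\cal L}$ at an interior point $y$.
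Then the joint law of the entries and the partial row and column sums, in any window of
fixed size whose rescaled position tends to $y$, converges to their law under $\nu_p$.
\end{Corollary}

For ASMs and UASMs the limit shape exists for all $x\geq1$ by~\cite{LT}, and for uniform
ASMs the slope $p$ can be computed from~\cite{BO}. The partition $\mu$ and the U--turn
boundary affect the local law only through this slope.

Finally we set $x=2$, the weight of~\cite{HK}. Restrict the height function of a domino
tiling to the even sublattice and halve it. Up to a constant this is a height function in
our sense on the rotated lattice, and uniform tilings give it the weight $2^{{\rm neg}}$.
The tiling is recovered by one fair coin for each plaquette of type $\tc$ of one of the
two signs~\cite{EKLP}. The non-extremal tilts correspond to ${\cal L}=(-1,1)^2$. By
Theorem~\ref{unique}, the translation invariant Gibbs measure on tilings with a given
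such tilt is the one obtained from $\nu_p$. Corollary~\ref{domain} therefore yields the
conjecture on local statistics in~\cite[Section~13]{CKP}.

\begin{Corollary}
Consider uniformly random domino tilings of simply connected regions whose rescaled
height functions converge to a limit shape. Near any interior point at which the limit
shape is differentiable with non-extremal tilt, the tiling converges in law, up to
translations preserving the chessboard colouring, to the translation invariant Gibbs
measure of that tilt.
\end{Corollary}

\end{document}
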